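\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sbar}{\bar{s}}
\newcommand{\Good}{\mathcal{A}}
\newcommand{\Lab}{\mathcal{I}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Gfun}{\mathcal{G}}

\title{On the Mixing Time of Metropolis--Hastings\\ for the Planted Clique Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spectral methods find a clique of size $C\sqrt n$ planted in a random graph on $n$ vertices. Markov chain Monte Carlo (MCMC) has not matched this guarantee: Jerrum's Metropolis process can miss cliques of size $n^{0.99}$, and the local dynamics known to succeed at size $C\sqrt n$ rely on a special initial state. We give a local Metropolis--Hastings chain that succeeds from every initial state. Its states are signed vertex subsets, and its target is a Bayesian posterior that depends only on the size of the subset and on a signed count of the edges inside it. For $C\sqrt n\le k\le n^{1-\delta}$, we prove that this posterior concentrates on the planted $k$-clique and that the worst-case mixing time is polynomial in $n$. If the prior excludes subsets of size above a small multiple of $n$, the posterior still concentrates but the mixing time is exponential in $k$. The proof builds canonical paths from a greedy forward--backward search, run on a coarse description of the state.
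\end{abstract}

\section{Introduction}

In the planted clique problem, one observes an Erd\H{o}s--R\'enyi graph $G(n,1/2)$ in which a hidden set of $k$ vertices has been completed to a clique, and the task is to find this set. The problem is a standard benchmark for computation in high-dimensional inference. Exhaustive search succeeds once $k\ge(2+\epsilon)\log_2 n$, while all known polynomial-time methods need $k$ of order $\sqrt n$. Sorting the degrees works for $k\ge C\sqrt{n\log n}$~\cite{Kucera}. The scale $\sqrt n$ is reached by spectral methods~\cite{AKS}, iterative pruning~\cite{FR,DGP} and message passing~\cite{DM}, and sum-of-squares lower bounds~\cite{Barak} suggest that it cannot be substantially improved.

The problem was introduced by Jerrum~\cite{Jerrum} as a test of MCMC, and most of what is known about MCMC for it is negative. Jerrum considered the Metropolis process on the cliques of the graph, and showed that for $k\le n^{1/2-\delta}$ it needs superpolynomial time from some initial states. Chen, Mossel and Zadik~\cite{CMZ} extended this failure to all $k\le n^{1-\delta}$, and to a simulated tempering version of the process. Gamarnik and Zadik~\cite{GZ} replaced cliques by dense subgraphs of a fixed size. They proved slow mixing for small $k$, and gave first-moment evidence that subgraphs much larger than the clique should help when $k\gg\sqrt n$. Simulations of tempered and mismatched samplers~\cite{Angelini,AFF} are also encouraging.

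The closest positive result is due to Gheissari, Jagannath and Xu~\cite{GJX}. They relax the clique constraint to a penalty, and prove that gradient descent and a low-temperature chain find the clique for $k\ge C\sqrt n$ when started from the full vertex set. They also show that these dynamics fail when started from the empty set. This leaves open the question in the worst-case form that Jerrum studied: \emph{is there a local Metropolis chain that finds planted cliques of size $O(\sqrt n)$ in polynomial time from every initial state?} One could of course hide a spectral algorithm inside the target distribution. We therefore ask, as in the works above, that the weight of a state depend on the graph only through an edge count within that state.

We answer this question affirmatively. We specify a simple hierarchical model in which a signed subset of unknown size has slightly biased edges, and we run Metropolis--Hastings on its posterior, changing at most two vertices per step. For $C\sqrt n\le k\le n^{1-\delta}$, the posterior puts mass $1-o(1)$ on the planted clique, and the chain mixes in polynomial time. To our knowledge, no chain of this kind was previously known to mix rapidly at the scale $\sqrt n$.

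Our approach comes from the analysis of Bayesian variable selection by Yang, Wainwright and Jordan~\cite{YWJ}. They bound a spectral gap by routing every state to the true model along the path of a greedy search, which enlarges underfitted models and prunes overfitted ones. Each step of their search multiplies the posterior by a power of the dimension, and this controls the congestion. In our problem, most states carry no information about the clique and their neighbors have nearly the same weight, so there is no such gain. We therefore write the posterior as a mixture of polynomially many rapidly mixing components, and run the greedy search on the labels of the components. On this small space it suffices that a path never loses more than a polynomial factor.

Several other ingredients are borrowed. The decomposition is in the spirit of Madras and Randall~\cite{MR}, and it linearizes a rank-one interaction by an auxiliary field, as Koehler, Lee and Risteski~\cite{KLR} do for low-rank Ising models. Mixing within a component uses the trickle-down method~\cite{Oppenheim,AL}; see~\cite{AKV,KSTZ} for related results on Ising models, including models with few active spins. The weights of the components are estimated by a version of Talagrand's lower-tail argument for high-temperature spin glasses~\cite{TalBook}.

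Section~\ref{SecBackground} sets up the problem and the sampler. Section~\ref{SecMain} describes the hierarchical model and states the results, which are proved in Section~\ref{SecProofs}. Section~\ref{SecDiscussion} lists some remaining questions. The appendices contain an example of slow mixing and two technical proofs.

\section{Background and problem formulation}
\label{SecBackground}

\subsection{The planted clique model}

Fix a set $K\subset[n]$ of size $k$. We observe a symmetric matrix $A$ with zero diagonal, where $A_{ij}=1$ denotes an edge and $A_{ij}=-1$ a non-edge. The entries with $i,j\in K$, $i\ne j$, equal $1$. The other entries above the diagonal are independent uniform signs. The size $k$ is known and $K$ is not.

A \emph{signed subset} is a vector $x\in\{0,\pm1\}^n$. Its support is the set of selected vertices, and $|x|$ is the size of the support. The score $x^TAx/2$ counts edges minus non-edges within each of the two sign classes, and subtracts the same count between the classes.

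Let $W$ be the matrix obtained from $A$ by setting the block $K\times K$ to zero. Then
\begin{equation}
\label{EqnSplit}
x^TAx=x^TWx+m(x)^2-\ell(x),\qquad\text{where } m(x)=\sum_{i\in K}x_i,\quad \ell(x)=\sum_{i\in K}|x_i|.
\end{equation}

\subsection{A Metropolis--Hastings algorithm}

Given a maximal size $\sbar$, let $\Omega=\{x\in\{0,\pm1\}^n: k\le|x|\le\sbar\}$. Let $\pi$ be a positive distribution on $\Omega$, extended by zero outside $\Omega$. With probability $1/2$ the chain stays at its current state $x$. Otherwise it does the following.
\begin{description}
\item[Step 1:] Draw $i,j\in[n]$ and $\sigma,\sigma'\in\{0,\pm1\}$ independently and uniformly.
\item[Step 2:] Form $y$ from $x$ by setting coordinate $i$ to $\sigma$ and then coordinate $j$ to $\sigma'$.
\item[Step 3:] Move to $y$ with probability $\min\{1,\pi(y)/\pi(x)\}$.
\end{description}
The proposal is symmetric, so the chain is reversible with respect to $\pi$. Write $x\sim y$ if $x$ and $y$ differ in one or two coordinates. For such pairs the transition probability is at least $(9n^2)^{-1}\min\{1,\pi(y)/\pi(x)\}$.

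Our target will satisfy $\pi(x)=\pi(-x)$, since $x$ and $-x$ describe the same model. The pair $\{X_t,-X_t\}$ then evolves as a reversible Markov chain, and it determines the selected vertices. Mixing times and spectral gaps always refer to this chain.

\subsection{Background on mixing times}

The mixing time $\tau_\epsilon$ is the first time at which the chain is within total variation distance $\epsilon$ of stationarity from every initial state. For a nonnegative measure $\nu$ and a function $f$, put
\[
\Dir_\nu(f)=\sum_{\{x,y\}:\,x\sim y}\min\{\nu(x),\nu(y)\}\,\big(f(x)-f(y)\big)^2 .
\]
This quantity is increasing and homogeneous in $\nu$. The variational formula for the spectral gap and the usual bound for lazy reversible chains~\cite[Chapters 12--13]{LP} give
\begin{equation}
\label{EqnGap}
\Gap\ \ge\ \frac1{9n^2}\,\inf_f\frac{\Dir_\pi(f)}{\Var_\pi(f)},
\qquad
\tau_\epsilon\le\Big\lceil\frac1{\Gap}\log\frac1{\epsilon\min_{x\in\Omega}\pi(x)}\Big\rceil ,
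\end{equation}
where the infimum is over nonconstant functions with $f(x)=f(-x)$.

\section{Main results and their consequences}
\label{SecMain}

\subsection{A Bayesian hierarchical model}

Given positive numbers $\beta_k,\ldots,\beta_{\sbar}$, consider the following working model for the graph:
\begin{align*}
&\text{Size prior:} && s \text{ is uniform on }\{k,\ldots,\sbar\};\\
&\text{Subset prior:} && x\mid s \text{ is uniform on }\{x\in\{0,\pm1\}^n:|x|=s\};\\
&\text{Edge model:} && (A_{ij})_{i<j}\mid x \text{ are independent signs with means }\tanh(\beta_s)\,x_ix_j .
\end{align*}
Its posterior is $\pi(x)=u(x)/\sum_{y\in\Omega}u(y)$, where for $s=|x|$
\begin{equation}
\label{EqnPosterior}
u(x)=w_s\exp\Big(\frac{\beta_s}2\,x^TAx\Big),
\qquad
w_s^{-1}=\binom ns\,2^s\,(\cosh\beta_s)^{\binom s2}.
\end{equation}
The working model only serves to define $\pi$. Probabilities over $A$ refer to the planted clique model.

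Fix $\delta\in(0,1/2)$. From now on $C$ denotes a constant that depends only on $\delta$ and may change from line to line, and $n$ is sufficiently large in terms of $\delta$.

\paragraph{Assumption A (Size of the clique):}
We have $C_0\sqrt n\le k\le n^{1-\delta}$, where $C_0=C_0(\delta)$ is a sufficiently large constant.

\paragraph{Assumption B (Choice of hyperparameters):}
The maximal size is $\sbar=\lfloor n/4\rfloor$. With $B=48/\delta$,
\begin{equation}
\label{EqnBeta}
\beta_s=\frac Bk\Big\{a_s+\Big(2-\frac sk\Big)_+\log n\Big\},
\qquad\text{where } a_s=6+\log\frac ns .
\end{equation}

These choices have a simple explanation. In a graph with no clique, the factor $w_s$ gives each size an expected total weight of one. A chain that knows nothing about $K$ is therefore free to grow to size $n/4$. At that size it contains many clique vertices by chance, and $\beta_sk$ is large enough to align their signs and attract others. Since $\beta_s$ decreases in $s$, an aligned state then gains weight by shedding the vertices outside $K$. The size thus plays the role of the temperature in simulated tempering~\cite{MP}. The second term in~\eqref{EqnBeta} removes the last few spurious vertices, and the signs keep the fluctuations of the degrees from acting as an external field.

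\subsection{Sufficient conditions for posterior concentration}

\begin{theorem}[Posterior concentration]
\label{ThmConc}
Under Assumptions A and B, we have $\pi(\{\one_K,-\one_K\})\ge1-1/n$ with probability at least $1-4n^{-2}$.
\end{theorem}

Concentration alone does not make the clique accessible to the chain. Large subsets have negligible posterior mass, and yet the chain needs them.

\begin{proposition}[Slow mixing under a small truncation]
\label{PropSlow}
There are constants $\epsilon_0,c_0>0$, depending only on $\delta$, with the following property. Suppose that Assumptions A and B hold, except that $k\le\sbar\le\epsilon_0n$. Then Theorem~\ref{ThmConc} remains true, but $\tau_{1/4}\ge e^{c_0k}$ with probability at least $1-C/n$.
\end{proposition}

The proof is in Appendix~\ref{AppSlow}. Truncation has the opposite effect in variable selection, where excluding large models is what ensures rapid mixing~\cite{YWJ}.

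\subsection{Sufficient conditions for rapid mixing}

\begin{theorem}[Rapid mixing]
\label{ThmMain}
Under Assumptions A and B, with probability at least $1-C/n$, the Metropolis--Hastings chain for the posterior~\eqref{EqnPosterior} satisfies
\[
\Gap\ge n^{-C}\qquad\text{and}\qquad\tau_\epsilon\le n^{C}\log(2/\epsilon)\quad\text{for all }\epsilon\in(0,1).
\]
\end{theorem}

Together, the two theorems give exact recovery from a single iterate, with no rounding or clean-up step.

\begin{corollary}
\label{CorRecovery}
Under Assumptions A and B, the following holds with probability at least $1-C/n$ over the graph. For every initial state in $\Omega$ and every $t\ge n^{C}$, the support of $X_t$ equals $K$ with probability at least $1-2/n$.
\end{corollary}

The initial state may be chosen by an adversary who knows both the graph and $K$. This is the regime in which the Metropolis process on cliques fails throughout Assumption A~\cite{CMZ}, and it is not covered by the guarantee of~\cite{GJX}. If $k$ is unknown, one can run the chain for each candidate value and keep the largest clique returned. The constant $C_0$ and the exponent in Theorem~\ref{ThmMain} are large, and we have not tried to optimize them.

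\section{Proofs}
\label{SecProofs}

We first deduce Theorem~\ref{ThmMain} from four lemmas. We then prove three of them, leaving one to Appendix~\ref{AppLevel}, and finish with Theorem~\ref{ThmConc} and Corollary~\ref{CorRecovery}.

Write $L=\log n$, $\gamma_s=\log\cosh\beta_s\le\beta_s^2/2$ and $\eta=1/250$. For $s\le2k$ we have $a_s\ge\delta L$. It follows from~\eqref{EqnBeta} that
\begin{equation}
\label{EqnBetaFacts}
Ba_s\le\beta_sk\le\frac{2Ba_s}{\delta}\le CL,
\qquad
0\le1-\frac{\beta_{s+1}}{\beta_s}\le\frac{1+2L}{s}.
\end{equation}
In particular $\beta_s\to0$ and $\gamma_sk\to0$ uniformly in $s$. The quantity $a_s^{5/2}\sqrt{s/n}$ is bounded by an absolute constant, so $\beta_s^2k\sqrt{sa_s}\le C\sqrt n/k$. We choose $C_0$ so large that
\begin{equation}
\label{EqnHighTemp}
24\,\beta_s^2k\sqrt{sa_s}\le\eta\quad\text{for all } k\le s\le\sbar,
\qquad\text{and hence}\qquad\beta_s^2s\le\eta .
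\end{equation}

\subsection{Proof of Theorem~\ref{ThmMain}}

Since $\log(1/\min_x\pi(x))\le n^3$, it suffices by~\eqref{EqnGap} to show that for every even function $f$ there is a number $f^*$ with
\begin{equation}
\label{EqnGoal}
\sum_{x\in\Omega}u(x)\big(f(x)-f^*\big)^2\le n^C\,\Dir_u(f).
\end{equation}

\paragraph{Decomposition of the posterior:}
Let $H=\lceil\beta_kk\rceil+1\le CL$, and define the set of \emph{labels}
\[
\Lab=\{k,\ldots,\sbar\}\times\{0,\tfrac1n,\tfrac2n,\ldots,H\},\qquad|\Lab|\le n^3 .
\]
Two labels are \emph{adjacent} if they differ by one grid step in one coordinate. For $\alpha=(s,h)\in\Lab$, define a distribution on $\{|x|=s\}$ and a weight by
\[
\mu_\alpha(x)=\frac1{Z_\alpha}\exp\Big(\frac{\beta_s}2x^TWx+h\,m(x)\Big),
\qquad
p_\alpha=w_s\,e^{-h^2/(2\beta_s)}Z_\alpha ,
\]
where $Z_\alpha$ is the normalizing constant. Let $\rho=\sum_\alpha p_\alpha\mu_\alpha$. By~\eqref{EqnSplit}, for $|x|=s$,
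\[
\rho(x)=u(x)\,e^{\beta_s\ell(x)/2}\sum_h\exp\Big(-\frac{(h-\beta_sm(x))^2}{2\beta_s}\Big).
\]
When $m(x)\ge0$, some grid point $h$ lies within $1/n$ of $\beta_sm(x)$. Using~\eqref{EqnBetaFacts}, we obtain
\begin{equation}
\label{EqnCompare}
\rho(x)\le n^Cu(x)\ \text{ for all }x,
\qquad
\rho(x)\ge u(x)/2\ \text{ if }m(x)\ge0 .
\end{equation}

We measure the noise by the norm
\[
\|M\|_{(s)}=\sup\big\{|v^TMv'|:\ \|v\|_2,\|v'\|_2\le1,\ \ \|v\|_1,\|v'\|_1\le\sqrt s\big\},
\]
and define the events $\Good_s=\{\beta_s^2k\,\|W\|_{(s)}\le\eta\}$. On $\Good_s$ we also have $\beta_s\|W\|_{(s)}\le\eta$. The first two lemmas say that each component mixes rapidly and communicates with its neighbors.

\begin{lemma}
\label{LemLevel}
Suppose that $\Good_s$ holds. Let $U\subset[n]$ with $|U|\ge2s$, let $0\le s'\le s$, and let $b\in\mathbb R^U$. Let $\nu(x)\propto\exp(\frac{\beta_s}2x^TWx+b^Tx)$ on $\{x\in\{0,\pm1\}^U:|x|=s'\}$. Then for all functions $f$ and vectors $v$,
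\[
\Var_\nu(f)\le e\,\Dir_\nu(f)
\qquad\text{and}\qquad
\Var_\nu(v^Tx)\le e\sum_{i\in U}\nu(x_i\ne0)\,v_i^2 .
\]
\end{lemma}

\begin{lemma}
\label{LemAdjacent}
Suppose that all the events $\Good_s$ hold. Then for adjacent labels $\alpha,\alpha'$ and all $f$,
\[
\min\{p_\alpha,p_{\alpha'}\}\,(\mu_\alpha f-\mu_{\alpha'}f)^2\le n^C\,\Dir_\rho(f).
\]
\end{lemma}

The third lemma identifies the weights up to polynomial factors. Let $c(h)=\cosh h-1$ and $(s)_j=s(s-1)\cdots(s-j+1)$. For real $h\ge0$ and $j\in\{0,\ldots,k\}$, define the deterministic function
\begin{equation}
\label{EqnPsi}
\Psi(s,h,j)=-\frac{h^2}{2\beta_s}+j\log c(h)+\log\Big[\binom kj\frac{(s)_j}{(n)_j}\Big]-\gamma_s\binom j2 ,
\end{equation}
with $0\log0=0$. One can think of $j$ as the number of clique vertices held in place by the field $h$.

\begin{lemma}
\label{LemWeights}
With probability at least $1-C/n$, all the events $\Good_s$ hold and
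\[
\Big|\log p_{(s,h)}-\max_{0\le j\le k}\Psi(s,h,j)\Big|\le CL\qquad\text{for all }(s,h)\in\Lab .
\]
\end{lemma}

\paragraph{Construction of the canonical paths:}
The function $\Psi$ is concave in $h$, with derivative $j\coth(h/2)-h/\beta_s$. Its maximizer $h_{s,j}$ therefore solves
\begin{equation}
\label{EqnField}
h\tanh(h/2)=\beta_sj .
\end{equation}
The solution increases with $j$, and $h_{s,0}=0$. The inequalities $\tanh z\le\min\{1,z\}$, $\coth z\le1+1/z$ and $h-h\tanh(h/2)\le1$ give
\begin{equation}
\label{EqnFieldFacts}
\beta_sj\le h_{s,j}\le\beta_sj+1\le H,
\qquad
2\beta_sj\le h_{s,j}^2\le\beta_sj\,(\beta_sj+3).
\end{equation}
Put $\Phi(s,j)=\Psi(s,h_{s,j},j)$. We also record that for $h>0$ and $j<k$,
\begin{equation}
\label{EqnIncrement}
\Psi(s,h,j+1)-\Psi(s,h,j)=\log c(h)+r_{s,j},
\qquad
r_{s,j}=\log\frac{(k-j)(s-j)}{(j+1)(n-j)}-\gamma_sj .
\end{equation}
As in~\cite{YWJ}, the paths are generated by iterating a greedy transition function.

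\begin{lemma}
\label{LemGreedy}
There is a map $\Gfun$ that sends each pair $(s,j)\ne(k,k)$ in $\{k,\ldots,\sbar\}\times\{0,\ldots,k\}$ to a pair $(s',j')$ in this set, differing from it by one in one coordinate, such that:
\begin{enumerate}
\item[(a)] the iterates of $\Gfun$ reach $(k,k)$ from every pair;
\item[(b)] $\Phi(s',j')\ge\Phi(s,j)$;
\item[(c)] if $j'=j$, then moreover $\Psi(s',h_{s,j},j)\ge\Phi(s,j)$.
\end{enumerate}
\end{lemma}

Work on the event of Lemma~\ref{LemWeights}. Fix a label $\alpha=(s_0,h_0)$, let $j_0$ maximize $\Psi(s_0,h_0,\cdot)$, and call the maximum $\Psi_0$. We first build a path along which $h$ varies continuously. Move $h$ from $h_0$ to $h_{s_0,j_0}$, which does not decrease $\Psi$. Then follow the iterates of $\Gfun$ from $(s_0,j_0)$. By (b), all of them satisfy $\Phi\ge\Psi_0$.
\begin{itemize}
\item For a step from $(s,j)$ to $(s',j)$, change the size while keeping $h=h_{s,j}$, and then move $h$ to $h_{s',j}$. By (c) and concavity, $\Psi$ does not decrease.
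\item For a step between $(s,j)$ and $(s,j+1)$, in either direction, move $h$ across $[h_{s,j},h_{s,j+1}]$. On this interval, concavity and~\eqref{EqnIncrement} give
\[
\Psi(s,h,j)\ge\Psi(s,h_{s,j+1},j)\ge\Phi(s,j+1)-H-L .
\]
\end{itemize}
Thus $\max_j\Psi(s,h,j)\ge\Psi_0-CL$ along the whole path. Now round each $h$ up to the grid. Since $c$ is increasing, this lowers $\Psi$ by at most $H/(n\beta_s)\le1$. After erasing loops, we obtain a path of adjacent labels from $\alpha$ to a label $\alpha^*$, the rounding of $(k,h_{k,k})$, which does not depend on $\alpha$. The path has length at most $|\Lab|$, and by Lemma~\ref{LemWeights},
\begin{equation}
\label{EqnPath}
p_{\alpha'}\ge n^{-C}p_\alpha\qquad\text{for every label $\alpha'$ on the path from $\alpha$ to $\alpha^*$.}
\end{equation}

\paragraph{Bounding the variance:}
Let $f$ be even and put $f^*=\mu_{\alpha^*}f$. Since $u$ is even, \eqref{EqnCompare} gives
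\[
\sum_xu(x)(f(x)-f^*)^2\le4\sum_x\rho(x)(f(x)-f^*)^2
=4\sum_{\alpha\in\Lab}p_\alpha\Big\{\Var_{\mu_\alpha}(f)+(\mu_\alpha f-f^*)^2\Big\}.
\]
As $p_\alpha\mu_\alpha\le\rho$, Lemma~\ref{LemLevel} yields $p_\alpha\Var_{\mu_\alpha}(f)\le e\,\Dir_\rho(f)$. For the second term, telescope along the path from $\alpha$ to $\alpha^*$. The Cauchy--Schwarz inequality, \eqref{EqnPath} and Lemma~\ref{LemAdjacent} yield $p_\alpha(\mu_\alpha f-f^*)^2\le|\Lab|^2n^C\Dir_\rho(f)$. Finally, $\Dir_\rho\le n^C\Dir_u$ by~\eqref{EqnCompare}. Summing over the at most $n^3$ labels proves~\eqref{EqnGoal}. \qed

\subsection{Proof of Lemma~\ref{LemGreedy}}

Since $\Phi$ is a maximum over $h$, property (b) follows whenever $\Psi$ does not decrease at the fixed field $h=h_{s,j}$. In particular, (c) implies (b) for steps that change the size.

We begin with a bound for backward steps. Let $s>k$ and $\Delta=\beta_{s-1}-\beta_s$. We have $h_{s,j}\ge\beta_sj$, $\gamma_{s-1}-\gamma_s\le\beta_{s-1}\Delta$ and $\beta_s/\beta_{s-1}\to1$. Therefore
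\begin{equation}
\label{EqnBackward}
\Psi(s-1,h_{s,j},j)-\Phi(s,j)
\ge\frac{j^2\Delta}2\Big(\frac{\beta_s}{\beta_{s-1}}-\beta_{s-1}\Big)-\log\frac s{s-j}
\ge\frac{j^2\Delta}4-\log\frac s{s-j}.
\end{equation}

\subsubsection{Case $s>2k$}

Here $\beta_s=Ba_s/k$. We distinguish three kinds of pairs.

\begin{enumerate}
\item[(i)] \emph{Forward step.} If $j\le k/B$ and $s<\sbar$, let $\Gfun(s,j)=(s+1,j)$. At the fixed field, the third term of~\eqref{EqnPsi} gains $\log\frac{s+1}{s+1-j}\ge\frac j{s+1}$, and the fourth does not decrease. Since $\beta_sj\le a_s$, by~\eqref{EqnFieldFacts} the first term loses
\[
\frac{h_{s,j}^2}{2\beta_s}\Big(\frac{\beta_s}{\beta_{s+1}}-1\Big)\le\frac{j\,(a_s+3)}{2s\,a_{s+1}}\le\frac{5j}{6s}\le\frac j{s+1}.
\]
We used $a_s\le a_{s+1}+1$ and $a_{s+1}\ge6$. This proves (c).

\item[(ii)] \emph{Recruiting step.} If $j<k/2$, and either $j>k/B$ or $s=\sbar$, let $\Gfun(s,j)=(s,j+1)$. In this range $e^{r_{s,j}}\ge\frac{k-j}{j+1}\cdot\frac s{4n}$.

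If $j>k/B$, then $h_{s,j}\ge a_s$, so $c(h_{s,j})\ge e^{a_s}/4=e^6n/(4s)$. As $k-j\ge j+1$, the increment~\eqref{EqnIncrement} is positive.

If $s=\sbar$ and $j\ge1$, then $c(h_{s,j})\ge h_{s,j}^2/2\ge\beta_sj$. The increment is at least $\log(\beta_sk/80)>0$.

If $s=\sbar$ and $j=0$, then $\Phi(s,1)\ge\Psi(s,\sqrt{2\beta_s},1)\ge\log(\beta_sks/n)-1>0=\Phi(s,0)$.

\item[(iii)] \emph{Backward step.} If $j\ge k/2$, let $\Gfun(s,j)=(s-1,j)$. Here $\Delta\ge B/(ks)$ and $j\le s/2$. The right side of~\eqref{EqnBackward} is thus at least $Bj/(8s)-2j/s>0$, which proves (c).
\end{enumerate}

\subsubsection{Case $s\le2k$}

Write $\beta=\beta_s$, and note that $\beta k\ge48L$. We claim that $\Phi(s,\cdot)$ first decreases and then increases. Extend $h_{s,z}$ to real $z\ge0$ by~\eqref{EqnField}. Differentiating the maximum over $h$ with respect to $z$ gives
\[
d_j:=\Phi(s,j+1)-\Phi(s,j)=\int_j^{j+1}\log c(h_{s,z})\,dz+r_{s,j}.
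\]
The derivative of $h\tanh(h/2)$ is at most $2\tanh(h/2)$, so
\begin{equation}
\label{EqnConvex}
\frac d{dz}\log c(h_{s,z})\ge\frac\beta2\coth^2(h_{s,z}/2)\ge\frac\beta2 .
\end{equation}
There are three ranges of $j$.
\begin{itemize}
\item If $\beta(j+1)\le9$, then $c(h_{s,j+1})\le C\beta(j+1)$ by~\eqref{EqnFieldFacts}. Hence $d_j\le\log(C\beta ks/n)\le\log(CLn^{-\delta})<0$.
\item If $\beta(j+1)>9$ and $j<k/2$, then by~\eqref{EqnConvex},
\[
d_{j+1}-d_j\ge\frac\beta2-\frac1{j+1}-\frac2{k-j-1}-\gamma_s\ge\frac\beta2-\frac\beta9-\frac5k-\frac{\beta^2}2>0 .
\]
\item If $k/2\le j<k$, then $\log c(h_{s,j})\ge24L-2$ and $r_{s,j}\ge-2L-1$, so $d_j>0$.
\end{itemize}
Consequently there is an integer $j_s$ with $1\le j_s\le\lceil k/2\rceil$ such that $d_j<0$ for $j<j_s$ and $d_j\ge0$ for $j\ge j_s$. Define
\[
\Gfun(s,j)=
\begin{cases}
(s+1,0)&\text{if }j=0,\\
(s,j-1)&\text{if }0<j<j_s,\\
(s,j+1)&\text{if }j_s\le j<k,\\
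(s-1,k)&\text{if }j=k\text{ and }s>k.
\end{cases}
\]
The first step satisfies (c) because $\Psi(\cdot,0,0)=0$. The next two satisfy (b) by the choice of $j_s$. For the last one, $\Delta\ge BL/k^2$, so the right side of~\eqref{EqnBackward} is at least $BL/4-L>0$.

\subsubsection{Termination}

A pair with $s\le2k$ and $j\ge j_s$ moves to $(s,k)$ and then to $(k,k)$. A pair with $s>2k$ and $j\ge k/2$ moves backward to $(2k,j)$, which is of the previous kind. Any other pair with $s>2k$ takes forward steps, if needed, and then recruiting steps until $j\ge k/2$. Finally, a pair with $s\le2k$ and $j<j_s$ moves to $(s,0)$ and then to $(2k+1,0)$. This proves (a). \qed

\subsection{Proof of Lemma~\ref{LemAdjacent}}

Let $\alpha=(s,h)$, and let $\alpha'$ be $(s,h+1/n)$ or $(s+1,h)$. We construct a map $x\mapsto y(x)$ on $\{|x|=s\}$ that changes at most one coordinate, is at most $n$-to-one, and satisfies
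\begin{equation}
\label{EqnTransport}
\mu_{\alpha'}(y(x))\ge n^{-C}\mu_\alpha(x).
\end{equation}
For $\alpha'=(s,h+1/n)$ the identity map works, because $|m(x)|\le n$.

Now let $\alpha'=(s+1,h)$. For $|x|=s$ we have $|x^TWx|\le s\|W\|_{(s)}\le s\eta/\beta_s$. By~\eqref{EqnBetaFacts}, replacing $\beta_s$ by $\beta_{s+1}$ changes the exponent $\frac{\beta_s}2x^TWx+h\,m(x)$ by at most $CL$. Obtain $y(x)$ by adding any vacant vertex $i$, with a sign $\sigma$ such that $\sigma(Wx)_i\ge0$. This lowers the exponent by at most $H$, so
\[
Z_{\alpha'}\mu_{\alpha'}(y(x))\ge n^{-C}Z_\alpha\mu_\alpha(x).
\]
Conversely, if $|y|=s+1$, then $\sum_iy_i(Wy)_i=y^TWy\le(s+1)\eta/\beta_{s+1}$. Some $i$ in the support therefore has $\beta_{s+1}y_i(Wy)_i\le\eta$, and deleting it lowers the exponent by at most $\eta+H$. Each $x$ arises from at most $2n$ states $y$, so $Z_{\alpha'}\le n^CZ_\alpha$. This proves~\eqref{EqnTransport}.

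By Jensen's inequality,
\[
(\mu_\alpha f-\mu_{\alpha'}f)^2\le2\sum_x\mu_\alpha(x)\big(f(x)-f(y(x))\big)^2+2\sum_x\mu_\alpha(x)\big(f(y(x))-\mu_{\alpha'}f\big)^2 .
\]
Multiply by $\min\{p_\alpha,p_{\alpha'}\}$. By~\eqref{EqnTransport}, we have $\min\{p_\alpha,p_{\alpha'}\}\mu_\alpha(x)\le n^C\min\{\rho(x),\rho(y(x))\}$, so the first sum contributes at most $n^C\Dir_\rho(f)$. The second contributes at most $n^Cp_{\alpha'}\Var_{\mu_{\alpha'}}(f)$, which is at most $n^C\Dir_\rho(f)$ by Lemma~\ref{LemLevel}. \qed

\subsection{Proof of Lemma~\ref{LemWeights}}

We use the following standard estimate, proved in Appendix~\ref{AppNorm}.

\begin{lemma}
\label{LemNorm}
Let $M$ be a symmetric $n\times n$ matrix with zero diagonal. Suppose that its entries above the diagonal are independent and centered, and that each lies in an interval of length $2$. Then $\|M\|_{(s)}\le23\sqrt{sa_s}$ with probability at least $1-e^{-s}$.
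\end{lemma}

By this lemma and~\eqref{EqnHighTemp}, all the events $\Good_s$ hold with probability at least $1-ne^{-k}$. Fix $\alpha=(s,h)$, and write $\beta=\beta_s$ and $Z=Z_\alpha$. We show that
\begin{equation}
\label{EqnTwoClaims}
\big|\log\E p_\alpha-\max_j\Psi(s,h,j)\big|\le CL
\qquad\text{and}\qquad
\Prob\big(Z\le n^{-4}\E Z\big)\le2e^4n^{-4}.
\end{equation}
Markov's inequality gives $\Prob(Z\ge n^4\E Z)\le n^{-4}$. The lemma then follows from a union bound over the at most $n^3$ labels.

\paragraph{The expected weight:}
For $|x|=s$ we have $\E\exp(\frac\beta2x^TWx)=(\cosh\beta)^{\binom s2-\binom{\ell(x)}2}$. Let $S$ be a uniform $s$-subset of $[n]$, and let $\ell=|S\cap K|$. Average over the signs, and expand $(\cosh h)^\ell=\sum_{J\subset S\cap K}c(h)^{|J|}$. This gives
\[
\E p_\alpha=e^{-h^2/(2\beta)}\,\E_S\Big[(\cosh h)^\ell e^{-\gamma_s\binom\ell2}\Big]
=\sum_{j=0}^ke^{\Psi(s,h,j)}\,\E_S\Big[e^{-\gamma_s\{\binom\ell2-\binom j2\}}\,\Big|\,J_j\subset S\Big],
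\]
where $J_j$ is any fixed $j$-subset of $K$. Given $J_j\subset S$, we have $0\le\binom\ell2-\binom j2\le k(\ell-j)$, and $\ell-j$ has mean at most $ks/n$. By Jensen's inequality, each conditional expectation lies between $\exp(-\beta^2k^2s/n)$ and $1$. Since $\beta^2k^2s/n\le Ca_s^2s/n\le C$, the first claim in~\eqref{EqnTwoClaims} follows.

\paragraph{A gradient bound:}
View $\log Z$ as a convex function of the real variables $W_{ij}$, where $i<j$ are not both in $K$. We claim that
\begin{equation}
\label{EqnGradient}
\|\nabla\log Z\|_2\le1\qquad\text{at every sign pattern }W\in\Good_s .
\end{equation}
Let $\bar x$ and $\Sigma$ be the mean and covariance of $\mu_\alpha$. The partial derivatives are $\beta(\Sigma_{ij}+\bar x_i\bar x_j)$, so
\begin{equation}
\label{EqnGradSplit}
\|\nabla\log Z\|_2^2\le\beta^2\|\Sigma\|_F^2+2\beta^2\|\bar x\|_2^2\,\|\bar x_{K^c}\|_2^2 .
\end{equation}
By Lemma~\ref{LemLevel}, the operator norm of $\Sigma$ is at most $e$. Its trace is at most $s$. The first term is thus at most $e\beta^2s\le e\eta$.

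For the second term, condition on $x_K=y$, and extend $y$ by zero to $[n]$. Put $b=\beta(Wy)_{K^c}$. For $\theta\in[0,1]$, let $\nu_\theta$ be the measure of Lemma~\ref{LemLevel} with $U=K^c$, $s'=s-|y|$ and field $\theta b$, and let $\Sigma_\theta$ be its covariance. The conditional law of $x_{K^c}$ is $\nu_1$. The mean of $\nu_0$ is zero by symmetry, and the mean of $\nu_\theta$ has derivative $\Sigma_\theta b$. Lemma~\ref{LemLevel} gives
\[
\|\Sigma_\theta b\|_2^2\le e\,b^T\Sigma_\theta b\le e^2\sum_i\nu_\theta(x_i\ne0)\,b_i^2\le e^2\max_{|T|=s}\|b_T\|_2^2\le e^2\beta^2k\,\|W\|_{(s)}^2 .
\]
The third step holds because the probabilities $\nu_\theta(x_i\ne0)$ sum to at most $s$. The last step holds because $s$-sparse unit vectors and $y/\sqrt k$ are admissible in the definition of $\|W\|_{(s)}$. Integrating over $\theta$ and averaging over $y$, we obtain on $\Good_s$
\[
\|\bar x_{K^c}\|_2^2\le\frac{e^2\eta^2}{\beta^2k}\le k,\qquad\text{and so}\qquad\|\bar x\|_2^2\le2k .
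\]
The right side of~\eqref{EqnGradSplit} is therefore at most $e\eta+4e^2\eta^2\le1$, which proves~\eqref{EqnGradient}.

\paragraph{The lower tail:}
Tilt the law of $W$ by the density $Z/\E Z$. The tilted law is a mixture, over $x$ with $|x|=s$, of product laws in which the free entries have means $\tanh(\beta)x_ix_j$. The matrix of means has Frobenius norm at most $\beta s\le\sqrt s$. By Lemma~\ref{LemNorm}, we have $\|W\|_{(s)}\le24\sqrt{sa_s}$ with tilted probability at least $1/2$. In view of~\eqref{EqnHighTemp},
\begin{equation}
\label{EqnTilt}
\E\big[Z\,\one_{\Good_s}\big]\ge\tfrac12\E Z .
\end{equation}

Let $\mathcal B$ be the set of sign patterns with $Z\le n^{-4}\E Z$. We may assume that it is nonempty. Let $D(W)$ be the Euclidean distance from $W$ to the convex hull of $\mathcal B$, in the free coordinates. Talagrand's convex distance inequality for independent uniform signs~\cite{Talagrand} states that
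\[
\E\,e^{D(W)^2/16}\le1/\Prob(\mathcal B).
\]
By convexity, $Z\le n^{-4}\E Z$ on the whole convex hull. For $W\in\Good_s$, the tangent plane inequality at $W$ and~\eqref{EqnGradient} then give
\[
\log Z(W)\le\log(n^{-4}\E Z)+D(W)\le\log(n^{-4}\E Z)+4+D(W)^2/16 .
\]
Inserting this into~\eqref{EqnTilt} yields $\frac12\le e^4n^{-4}/\Prob(\mathcal B)$. This is the second claim in~\eqref{EqnTwoClaims}. \qed

\subsection{Proof of Theorem~\ref{ThmConc}}

Put $\tilde\beta_s=\beta_s-\gamma_s$ and $N_s=\binom ns2^s$. The function $\beta\mapsto\beta-\log\cosh\beta$ has slope at least $1/2$ on $[0,\beta_k]$. Hence $\tilde\beta_s\ge\beta_s/2$ and $\tilde\beta_k-\tilde\beta_s\ge(\beta_k-\beta_s)/2$.

The weight $u(\one_K)=N_k^{-1}\exp(\tilde\beta_k\binom k2)$ is deterministic. By symmetry, it suffices to compare it with the other states that have $m(x)\ge0$. Suppose that such a state has size $s=k+d'$, and has exactly $k-d$ entries equal to $+1$ in $K$. Then $0\le m(x)\le k-d\le\ell(x)$, so
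\begin{equation}
\label{EqnFirstMoment}
\E u(x)=N_s^{-1}\exp\Big\{\frac{\beta_s}2\big(m(x)^2-\ell(x)\big)-\gamma_s\binom{\ell(x)}2\Big\}
\le N_s^{-1}\exp\Big\{\tilde\beta_s\binom{k-d}2\Big\}.
\end{equation}

\paragraph{Step 1:} Consider the sizes $s\le2k$. Here $\beta_k-\beta_s\ge BLd'/k^2$ and $\beta_s\ge48L/k$. Therefore
\[
\tilde\beta_k\binom k2-\tilde\beta_s\binom{k-d}2\ge(\tilde\beta_k-\tilde\beta_s)\binom k2+\tilde\beta_s\frac{d(k-1)}2\ge6L(d+d').
\]
There are at most $n^d(2n)^{d+d'}\le n^{3(d+d')}$ states with given $(d,d')$, and $N_s\ge N_k$. The only state with $d=d'=0$ is $\one_K$. The expected total weight of the others is at most
\[
u(\one_K)\sum_{(d,d')\ne(0,0)}n^{-3(d+d')}\le3n^{-3}u(\one_K).
\]

\paragraph{Step 2:} For $s>2k$ we have $\beta_k-\beta_s\ge BL/k$. There are $N_s$ states of size $s$. By~\eqref{EqnFirstMoment}, the expected total weight over all these sizes is at most
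\[
n\,(2n)^k\,e^{-BL(k-1)/4}\,u(\one_K)\le n^{-3}u(\one_K).
\]

By Markov's inequality, the states other than $\pm\one_K$ have total weight at most $2u(\one_K)/n$ with probability at least $1-4n^{-2}$. \qed

\subsection{Proof of Corollary~\ref{CorRecovery}}

Take $\epsilon=1/n$ in Theorem~\ref{ThmMain}. For $t\ge\tau_{1/n}$ and any initial state, the probability that $X_t=\pm\one_K$ is at least $\pi(\{\pm\one_K\})-1/n$. By Theorem~\ref{ThmConc}, this is at least $1-2/n$. \qed

\section{Discussion}
\label{SecDiscussion}

The known failures of MCMC for planted cliques are caused by the choice of state space and target. Locality, reversibility and worst-case initialization are all compatible with success at the scale $\sqrt n$. Our canonical paths reach the clique by way of subsets of linear size, and Proposition~\ref{PropSlow} shows that our chain cannot do without them. This supports the view of Gamarnik and Zadik~\cite{GZ} that overparametrization helps local search.

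Several questions remain. We do not know whether the signs can be dropped. For unsigned subsets, the degrees act as a random external field, and the proof of Lemma~\ref{LemWeights} no longer applies. It would also be interesting to find the smallest constant $C_0$ attainable by a chain of this kind, and to compare it with the constant $e^{-1/2}$ of message passing~\cite{DM}. Finally, our comparisons lose polynomial factors freely, so the true mixing time may be far below the bound in Theorem~\ref{ThmMain}.

\appendix

\section{Example of slow mixing}
\label{AppSlow}

We prove Proposition~\ref{PropSlow}. Lowering $\sbar$ only removes competitors of $\pm\one_K$, so Theorem~\ref{ThmConc} still holds. It does not change the weights $u(x)$ and $p_\alpha$ of the remaining states and labels.

Let $\zeta=\delta/(4B)$ and $m_0=\lceil\zeta k\rceil$, and define
\[
S=\{x:|m(x)|<m_0\},\qquad\partial S=\{x:m_0\le|m(x)|<m_0+4\}.
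\]
One step changes $m$ by at most $4$, so the chain can leave $S$ only by entering $\partial S$. Choose $\epsilon_0$ so small that $a_s\ge4(7-\log\zeta)$ for all $s\le\epsilon_0n$. For $x$ uniform on $\{|x|=s\}$, the probability that $\ell(x)\ge m_0$ is then at most
\begin{equation}
\label{EqnRare}
\binom k{m_0}\Big(\frac sn\Big)^{m_0}\le e^{m_0(7-\log\zeta-a_s)}\le e^{-3m_0a_s/4}.
\end{equation}
On $\partial S$ we have $\beta_sm(x)^2/2\le m_0a_s/2$ by~\eqref{EqnBetaFacts}. The identity in~\eqref{EqnFirstMoment} therefore gives $\E u(\partial S)\le ne^{-m_0}$.

Now take $\alpha=(k,0)$. By Lemma~\ref{LemWeights}, we have $p_\alpha\ge n^{-C}$ with probability at least $1-C/n$. By~\eqref{EqnRare}, we have $\E[p_\alpha\mu_\alpha(S^c)]\le e^{-m_0}$. Markov's inequality and~\eqref{EqnCompare} show that, with probability at least $1-C/n$,
\[
u(S)\ge n^{-C}p_\alpha\mu_\alpha(S)\ge n^{-C},\qquad u(\partial S)\le n^2e^{-m_0},\qquad\pi(S)\le1/n .
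\]
The bottleneck bound~\cite[Chapter 7]{LP} gives $\tau_{1/4}\ge\pi(S)/(4\pi(\partial S))\ge e^{\zeta k/2}$. \qed

\section{Proof of Lemma~\ref{LemLevel}}
\label{AppLevel}

The case $s'=0$ is trivial. Regard $x$ as the set of its $s'$ signed vertices $(i,x_i)$. A \emph{face} is a subset of such a set. The \emph{link} of a face $z$ with $|z|\le s'-2$ is the weighted graph on the signed vertices that can be added to $z$, in which the edge $\{q,q'\}$ has weight $\nu(x\supset z\cup\{q,q'\})$. The \emph{down-up walk} deletes a uniform element of $x$, leaving a face $z$, and then resamples from $\nu(\cdot\mid x\supset z)$.

We use two published results. Both assume that all links are connected, which is clear here. Eigenvalues refer to the random walks on the links.
\begin{itemize}
\item (Oppenheim~\cite{Oppenheim}.) If the links of all faces of size $i\ge1$ have second eigenvalue at most $\lambda<1$, then the links of all faces of size $i-1$ have second eigenvalue at most $\lambda/(1-\lambda)$.
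\item (Alev and Lau~\cite{AL}.) If the links of all faces of size $i$ have second eigenvalue at most $\lambda_i$, for $0\le i\le s'-2$, then the down-up walk has spectral gap at least $\frac1{s'}\prod_i(1-\lambda_i)$.
\end{itemize}

\paragraph{Reduction to the last links:}
We show below that links of faces of size $s'-2$ have second eigenvalue at most $1/(2s)$. By the first result, all links then have second eigenvalue at most $1/s$. By the second, the down-up walk has gap at least $1/(es')$, which is also obvious when $s'=1$. Thus
\[
\Var_\nu(f)\le e\,s'\,\E_z\big[\Var_\nu(f\mid x\supset z)\big],
\]
where $z$ is obtained by deleting a uniform element from a sample of $\nu$.

For $f=v^Tx$, the conditional variance is at most the conditional mean of $v_i^2$, where $i$ is the deleted vertex. This gives the second claim of the lemma. For general $f$, the face $z$ has probability $\nu_z/s'$, where $\nu_z=\nu(x\supset z)$. The right side therefore equals
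\[
e\sum_z\ \sum_{\{x,y\}:\,x,y\supset z}\frac{\nu(x)\nu(y)}{\nu_z}\big(f(x)-f(y)\big)^2 .
\]
Each pair $x\ne y$ in this sum satisfies $x\sim y$ and occurs for one $z$ only. Moreover $\nu(x)\nu(y)/\nu_z\le\min\{\nu(x),\nu(y)\}$. This gives the first claim.

\paragraph{The last links:}
Fix a face $z$ of size $s'-2$, and write $\beta=\beta_s$. The indices $i,j$ below range over the vacant vertices of $U$, of which there are at least $s+2$. Up to a constant factor, the link has weights
\[
M_{i\sigma,j\sigma'}=c_{i\sigma}\,c_{j\sigma'}\,e^{\beta W_{ij}\sigma\sigma'}\,\one\{i\ne j\},
\qquad
c_{i\sigma}=e^{\sigma(b_i+\beta(Wz)_i)} .
\]
For a vector $\phi$, let $Q=\sum_{i,\sigma}\phi_{i\sigma}^2\sum_{j,\sigma'}M_{i\sigma,j\sigma'}$, and set
\[
v_{i\sigma}=c_{i\sigma}\phi_{i\sigma},\qquad g_i=v_{i+}+v_{i-},\qquad d_i=v_{i+}-v_{i-}.
\]
By the Courant--Fischer theorem, it suffices to prove that $\phi^TM\phi\le Q/(2s)$ on the hyperplane $\sum_ig_i=0$.

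Since $W_{ij}\in\{0,\pm1\}$, we have $e^{\beta W_{ij}\sigma\sigma'}=\cosh(\beta W_{ij})+\sigma\sigma'W_{ij}\sinh\beta$. On the hyperplane, $\sum_{i\ne j}g_ig_j=-\|g\|_2^2$. Using $\cosh\beta-1\le\beta^2\le\eta/s$ and $\sinh(\beta)\|W\|_{(s)}\le2\eta$, we get
\begin{equation}
\label{EqnLink}
\phi^TM\phi\le-\|g\|_2^2+\frac\eta s\|g\|_1^2+2\eta\Big(\|d\|_2^2+\frac{\|d\|_1^2}s\Big).
\end{equation}
Let $\omega_i=c_{i+}+c_{i-}\ge2$ and $\Gamma=\sum_i\omega_i$. Since $e^{-\beta}\ge1/2$,
\begin{equation}
\label{EqnQ}
Q\ge\frac12\sum_{i,\sigma}(\Gamma-\omega_i)\frac{v_{i\sigma}^2}{c_{i\sigma}} .
\end{equation}

For each $i$, choose a sign $\sigma$ with $c_{i\sigma}\le1$, and let $v_i^\circ=v_{i\sigma}$. As $\Gamma-\omega_i\ge2s$, inequality~\eqref{EqnQ} gives $\|v^\circ\|_2^2\le Q/s$. Also $|d_i|\le|g_i|+2|v_i^\circ|$, so
\[
\|d\|_2^2\le2\|g\|_2^2+8Q/s .
\]

Next let $i_0$ maximize $\omega_i$. For $i\ne i_0$ we have $\Gamma-\omega_i\ge\Gamma/2$. By the Cauchy--Schwarz inequality and~\eqref{EqnQ},
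\[
\sum_{i\ne i_0}\sum_\sigma|v_{i\sigma}|\le\Big(\Gamma\sum_{i\ne i_0}\sum_\sigma\frac{v_{i\sigma}^2}{c_{i\sigma}}\Big)^{1/2}\le2\sqrt Q .
\]
Since $\sum_ig_i=0$, it follows that $|g_{i_0}|\le2\sqrt Q$, and then that $|d_{i_0}|\le4\sqrt Q$. Hence $\|g\|_1\le4\sqrt Q$ and $\|d\|_1\le6\sqrt Q$. Substituting into~\eqref{EqnLink} gives
\[
\phi^TM\phi\le-(1-4\eta)\|g\|_2^2+\frac{104\,\eta\,Q}s\le\frac Q{2s},
\]
as required. \qed

\section{Proof of Lemma~\ref{LemNorm}}
\label{AppNorm}

Let $\|v\|_2\le1$ and $\|v\|_1\le\sqrt s$. Split $v$ into blocks of $s$ coordinates, in order of decreasing magnitude. The Euclidean norms of the blocks sum to at most $\|v\|_2+\|v\|_1/\sqrt s\le2$. So $\|M\|_{(s)}$ is at most four times the largest operator norm of an $s\times s$ submatrix.

For each $s$-subset of coordinates, take a $1/4$-net of its unit sphere with at most $9^s$ points. Then $\|M\|_{(s)}\le8\max v^TMv'$, where the maximum is over at most $(9en/s)^{2s}$ pairs of net points. In the sum $v^TMv'=\sum_{i<j}M_{ij}(v_iv_j'+v_jv_i')$, the squared coefficients add up to at most $2$. Hoeffding's inequality gives $\Prob(v^TMv'>\xi)\le e^{-\xi^2/4}$. With $\xi^2=8sa_s$, the union bound is at most $(9e^{-5})^{2s}\le e^{-s}$, and $8\xi\le23\sqrt{sa_s}$. \qed

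\end{document}
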